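\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,parskip}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\M{\mathsf{M}}
\def\sP{\mathsf{P}}
\def\sK{\mathsf{K}}
\def\sk{\mathsf{k}}
\def\se{\mathsf{e}}
\def\sd{\mathsf{d}}
\def\sD{\mathsf{D}}
\def\sZ{\mathsf{Z}}
\def\cD{\mathcal{D}}
\def\div{\operatorname{div}}

\begin{document}

\title[Uniqueness for the thin film equation]{Uniqueness of weak solutions to the thin film equation via singular manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the mobility exponents $n$ for which the one-dimensional thin film equation has exactly one weak solution for every nonnegative initial value in $H^1$. This is the case if and only if $n\geq 8$. For every $n\geq 2$, we also show that a smooth nonnegative initial value, with an arbitrary zero set, determines the weak solution for a short time. When $2\leq n<3$, the same holds in two and three dimensions. The uniqueness proofs treat the wetted set as a singular manifold whose singularity function is a power of the initial value.
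\end{abstract}
\maketitle

\section{\bf Introduction}

The aim of this article is to find out when a nonnegative weak solution of the thin film equation
\begin{equation}\label{TFE}
\partial_t u+\div(u^n\nabla\Delta u)=0,\qquad u(0)=u_0\geq 0,
\end{equation}
is determined by $u_0$. Here $n>0$. The values $n=2$ and $n=3$ correspond to Navier slip and to no slip. F.~Bernis and A.~Friedman \cite{BF90} constructed weak solutions in one dimension. They proved uniqueness for $n\geq4$ and strictly positive $u_0$, a case in which the equation never degenerates. For data with zeros, uniqueness is a long-standing open problem; see \cite[Section~2]{CFM} for a recent account. As far as we know, there has been no exponent for which it was known to hold for all data of finite energy.

Our starting point is an idea of Y.~Shao \cite{Shao}. Informally, $(\M,g;\rho)$ is a {\em singular manifold} in the sense of H.~Amann \cite{Ama13} if $\M$ is covered by patches of size about $\rho$ that all look alike once magnified to unit size. An operator with principal symbol comparable to $\rho^4|\xi|^4$ is uniformly elliptic in these patches. It can be estimated in each patch separately, and one then takes the supremum over all patches. No condition at the singular ends is needed. Equation \eqref{TFE} has this structure as long as $u^n\sim\rho^4$. With $\rho$ a power of the distance to the boundary of a smooth domain, Shao obtained solutions that are unique in a weighted H\"older class. Whether other weak solutions exist is not studied in \cite{Shao}.

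We let the initial value choose the manifold,
\begin{equation}\label{mfd}
\M:=\{u_0>0\},\qquad \rho:=u_0^{n/4},
\end{equation}
and ask whether {\em every} weak solution must satisfy $u^n\sim\rho^4$. On the circle $\T=\R/\mathbb{Z}$ this leads to a complete answer. Weak solutions are defined at the end of this section.

\begin{theorem}\label{Thm1}
Consider \eqref{TFE} on $\T$.
\begin{itemize}
\item[(a)] If $n\geq8$, then every nonnegative $u_0\in H^1(\T)$ has exactly one weak solution. Its zero set is independent of time. Convergence of the data in $H^1$ implies locally uniform convergence of the solutions.
\item[(b)] If $0<n<8$, then some nonnegative $u_0\in H^1(\T)$ has two weak solutions. For $4\leq n<8$ they can be chosen to differ on every interval $(0,T)$, and to be both limits of positive classical solutions whose data converge to $u_0$ in $H^1$.
\end{itemize}
\end{theorem}

The number $8$ has a simple origin. A patch at height $h$ has length $h^{n/4}$, so an $H^1$-function varies on it by $O(h^{n/8})$. This is $O(h)$ as $h\to0$ precisely when $n\geq8$.

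Non-uniqueness for small $n$ goes back to E.~Beretta, M.~Bertsch and R.~Dal~Passo \cite{BBD95}. The usual way to make a zero disappear is an entropy estimate, which requires at least $\int u_0^{3-n}<\infty$. An $H^1$-function with a zero cannot satisfy this when $n\geq5$. The new range in (b) is therefore $5\leq n<8$. To reach it we use a chain of droplets accumulating at one point, separated by necks that are tuned to give way one after another.

Below the threshold, uniqueness survives for a large class of data. Put
$$\sk(u_0):=\sup_{h>0}\ h^{n/4-2}\int_{\{u_0<h\}}|u_0'|^2\,dx .$$

\begin{theorem}\label{Thm2}
Let $0<n<8$, $0\leq u_0\in H^1(\T)$ and $\sk(u_0)<\infty$. Then there is $T^*\in(0,\infty]$ such that on $[0,T^*)$ all weak solutions coincide and have the same zero set as $u_0$. If $T^*<\infty$, then $\sk(u(t))\to\infty$ as $t\uparrow T^*$.

The hypothesis holds if $n\geq2$ and $u_0\in C^4(\T)$. It also holds if $n\geq4$ and $u_0'$ has bounded variation.
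\end{theorem}

No entropy inequality and no contact angle is imposed here. In higher dimensions we work with the energy-dissipating weak solutions of G.~Gr\"un \cite{Gr04}, recalled in Section~4.2.

\begin{theorem}\label{Thm3}
Let $m\in\{2,3\}$, $2\leq n<3$ and $0\leq u_0\in C_c^\infty(\R^m)$. Then there is $T>0$, depending only on $n$ and $u_0$, such that all energy-dissipating weak solutions of \eqref{TFE} on $\R^m$ coincide on $[0,T]$.
\end{theorem}

The earlier uniqueness theorems with a free boundary that we know of compare solutions which are both assumed to have a certain structure near that boundary. Besides \cite{Shao}, this applies to the theories near stationary solutions and traveling waves in \cite{GKO08,GP18,GW,John15}. The closest work is that of R.~Taranets and M.~Chugunova, who treat one-dimensional classes described by the behavior at the contact points, including waiting-time solutions for $7/4<n<4$; see \cite{TC26} and the references there. In our results this structure is a conclusion, and the zero set of $u_0$ may be any closed set. We point out that Theorems~\ref{Thm2} and \ref{Thm3} cover a period during which the free boundary is at rest. Uniqueness of zero contact angle solutions with a moving free boundary is not addressed.

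Section~2 collects local estimates. Section~3 proves uniqueness for solutions that respect the structure \eqref{mfd} and shows that this property propagates. Section~4 derives the three uniqueness statements. The counterexamples are built in Section~5.

\textbf{Assumptions on solutions:} A {\em weak solution} on $\T$ is a nonnegative function $u\in C(\T\times[0,\infty))$ with $u(0)=u_0$ and the following properties.
\begin{itemize}
\item[(W1)] $u$ is smooth in $\sP:=\{(x,t):t>0,\ u(x,t)>0\}$.
\item[(W2)] For every $t>0$, we have $u(t)\in H^1(\T)$ and
$$\frac12\int u_x(t)^2+\int_0^t\int_{\{u>0\}}u^nu_{xxx}^2\leq\frac12\int|u_0'|^2 .$$
\item[(W3)] $u_t+J_x=0$ in distributions, where $J:=u^nu_{xxx}$ in $\sP$ and $J:=0$ elsewhere.
\end{itemize}
This is the notion of \cite{BF90} together with the energy inequality. Mass is conserved, so $\|u\|_\infty\le2\|u_0\|_{H^1}$. By (W2) and weak continuity, $u(t)\to u_0$ in $H^1$ as $t\to0$.

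\textbf{Notations:} The letters $c,C$ denote positive constants, and $f\sim g$ means $cf\leq g\leq Cf$. The ball of radius $r$ about $0$ is $B_r$. The {\em local representation} of $u$ at the point $x_0$ and height $\lambda$ is
\begin{equation}\label{loc}
U(y,t):=\lambda^{-1}u(x_0+\lambda^{n/4}y,t).
\end{equation}
It solves the same equation, and time is not rescaled.

\section{\bf Preliminaries}

\subsection{\bf Estimates in one patch}
The first estimate is the H\"older bound of \cite{BF90}.

\begin{prop}\label{P:holder}
Let $w$ be continuous with $w_t+j_y=0$ on $(-r,r)\times I$, and let $\sup_t\|w_y\|_2+\|j\|_2\leq A$. Then $|w(0,t)-w(0,s)|\leq CA|t-s|^{1/8}$ whenever $s,t\in I$ and $|t-s|\leq r^4$.
\end{prop}
\begin{proof}
Let $\psi$ be a mollifier of width $\delta=|t-s|^{1/4}$. At each time, $|w(0,\cdot)-\int\psi w|\leq A\delta^{1/2}$. Moreover, $|\int\psi\,(w(t)-w(s))|\leq CA|t-s|^{1/2}\delta^{-3/2}$.
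\end{proof}

On $\T$ the function $\rho$ is not smooth. We therefore replace the H\"older theory of \cite{Shao} by the following $L_2$-estimate.

\begin{prop}\label{P:patch}
Let $B\subset\R^m$ be a ball, $\zeta\in C_c^\infty(B,[0,1])$ and $W\in H^3_{loc}(B)$. If $j=a\nabla\Delta W+F$ with $1/A\leq a\leq A$, then
$$\int j\cdot\nabla\div(\zeta^6\nabla W)\geq c\int\zeta^6|j|^2-C\int_B(W^2+|F|^2),$$
where $c,C$ depend only on $A$ and $\zeta$.
\end{prop}
\begin{proof}
Let $X_0,\dots,X_3$ be the $L_2(B)$-norms of $W$, $\zeta\nabla W$, $\zeta^2\nabla^2W$ and $\zeta^3\nabla\Delta W$. Integration by parts gives $X_1^2\leq CX_0(X_1+X_2)$ and $X_2^2\leq CX_1(X_2+X_3)$. Hence $X_1+X_2\leq\varepsilon X_3+C_\varepsilon X_0$ for every $\varepsilon>0$. The left side of the assertion is at least
$$X_3^2/A-CX_3(X_1+X_2)-C\|F\|_2(X_1+X_2+X_3).$$
Since $\int\zeta^6|j|^2\leq C(X_3^2+\|F\|_2^2)$, Young's inequality finishes the proof.
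\end{proof}

\subsection{\bf Positive solutions and compactness}
For $\varepsilon>0$ put $f_\varepsilon(s):=s^n$ if $n\geq4$, and $f_\varepsilon(s):=(\varepsilon s^{-4}+s^{-n})^{-1}$ if $n<4$. We recall the existence theory of \cite{BF90}; see also \cite{BBD95,BP96}.

\begin{prop}\label{P:BF}
{\rm(a)} For positive $u_0\in H^1(\T)$, the equation $u_t+(f_\varepsilon(u)u_{xxx})_x=0$ has a unique global positive solution that is continuous, is smooth for $t>0$, and satisfies {\rm(W2)} with $f_\varepsilon(u)$ in place of $u^n$. It has a positive lower bound depending only on $n$, $\varepsilon$, $\min u_0$ and $\|u_0\|_{H^1}$.

{\rm(b)} Let $u^j$ be weak solutions, or solutions as in {\rm(a)} with $\varepsilon_j\to0$, and let $u^j(0)\to u_0$ in $H^1$. Then a subsequence converges locally uniformly, and in $C^\infty_{loc}(\sP)$, to a weak solution with initial value $u_0$.
\end{prop}

In (b), equicontinuity comes from Proposition~\ref{P:holder} and smooth convergence from Schauder estimates. The flux on $\{u^j\leq\delta\}$ is $O(\delta^{n/2})$ in $L_2$, and (W2) passes to the limit by lower semicontinuity. In particular, every nonnegative $u_0\in H^1(\T)$ has a weak solution.

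\subsection{\bf Thin regions}
The next two propositions are needed only in Section~5. The first is a uniform version of the fact, known from \cite{BBD95}, that the support does not expand when $n\geq4$.

\begin{prop}\label{P:dry}
Let $n\geq4$, let $I\subset\T$ be an open interval, and let $A,T,\delta>0$. There is $\delta'>0$ such that every weak solution with $\|u_0\|_{H^1}\leq A$ and $u_0\leq\delta'$ on $I$ satisfies
$$|\{x\in I:u(x,t)<\delta\}|\geq|I|/2,\qquad 0\le t\leq T.$$
In particular, if $u_0=0$ on $I$, then $u=0$ on $I\times[0,\infty)$.
\end{prop}
\begin{proof}
Take $\phi\in C_c^1(I,[0,1])$ with $\int\phi\geq\frac34|I|$. Let $\chi_0$ be smooth and decreasing, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. Put $\chi(s):=\chi_0(\varepsilon\log(s/\delta))$ and $\delta':=\delta e^{-1/\varepsilon}$. Then $s|\chi'|+s^2|\chi''|\leq C\varepsilon$. Since $u^{n/2}\leq Cu^2$,
$$\Big|\frac{d}{dt}\int\phi\chi(u)\Big|=\Big|\int J\big(\phi\chi''(u)u_x+\phi'\chi'(u)\big)\Big|\leq C\varepsilon\Big(\int_{\{u>0\}}u^nu_{xxx}^2\Big)^{1/2}.$$
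So $\int\phi\chi(u(t))\geq\frac34|I|-C\varepsilon\sqrt T$, and we choose $\varepsilon$ small. For the last assertion, apply this to every subinterval of $I$ and every $\delta$.
\end{proof}

The second is a local entropy estimate in the manner of \cite{BBD95,Be96}. We allow the cut-off to depend on the mass coordinate as well as on the position.

\begin{prop}\label{P:ent}
Let $n\geq4$ and $\gamma:=n-7/4$. Let $u$ be a positive classical solution on $[-4,4]\times(0,T)$ that is even in $x$, and put $M(x,t):=\int_0^xu(\cdot,t)$. Let $\phi=\phi(x,z)\in C^2(\R^2,[0,1])$ vanish for $|x|\geq3$. If $B\geq1$ bounds both $u$ and $\|\phi\|_{C^2}$, then
$$\frac{d}{dt}\int\phi(x,M)^4u^{-\gamma}\,dx\leq C(n)B^{18}.$$
\end{prop}
\begin{proof}
Write $\varphi:=\phi(x,M)$. By symmetry $M_t=-J$. Hence the derivative in question equals
$$\int u_{xxx}\big(\gamma(\gamma+1)\varphi^4u^{-1/4}u_x-\varphi^3g\,u^{3/4}\big),\qquad g:=4\gamma\phi_x+4(\gamma+1)\phi_zu .$$
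Here $|\varphi_x|+|g|\leq CB^2$ and $|\partial_xg|\leq CB^3+CB|u_x|$. Put
$$X:=\varphi^2u^{-1/8}u_{xx},\qquad Y:=\varphi^2u^{-9/8}u_x^2,\qquad Z:=u^{7/8},$$
$$\mathcal E:=B^4\int_{-3}^3\big(|X|\sqrt{YZ}+|X|Z+Y\sqrt{YZ}\big).$$
After one integration by parts the derivative becomes $-\gamma(\gamma+1)\int(X^2-\frac14XY)+O(\mathcal E)$. From $\int(\varphi^4u^{-5/4}u_x^3)_x=0$ we get $\int(3XY-\frac54Y^2)=O(\mathcal E)$. Thus the derivative is
$$-\gamma(\gamma+1)\int\Big(X^2-XY+\frac5{16}Y^2\Big)+O(\mathcal E).$$
The quadratic form is positive definite, so Young's inequality gives the upper bound $CB^{16}\int_{-3}^3Z^2\leq CB^{18}$.
\end{proof}

\section{\bf The wetted set as a singular manifold}

\subsection{\bf Uniformly regular solutions}
We call a weak solution on $\T$ {\em uniformly regular} on $[0,T]$ if
$$\sK_T(u):=\sup_{h>0}\ h^{n/4-2}\Big(\sup_{t\leq T}\int_{\{h<u<2h\}}u_x^2+\int_0^T\int_{\{h<u<2h\}}u^nu_{xxx}^2\Big)<\infty .$$
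Passing to \eqref{loc} multiplies both integrals by $\lambda^{n/4-2}$ and divides heights by $\lambda$. It therefore leaves $\sK_T$ unchanged.

\begin{prop}\label{P:atlas}
Let $\sK_T(u)+\|u\|_\infty\leq K$. There are $r,\tau,C>0$, depending only on $n$ and $K$, with the following property. If $t_0\in[0,T]$ and $\lambda:=u(x_0,t_0)>0$, then on $(-r,r)\times\{t\in[0,T]:|t-t_0|\leq\tau\}$ the function \eqref{loc} satisfies
\begin{equation}\label{patchbd}
\frac12<U<2,\qquad \sup_t\int U_y^2+\iint U_{yyy}^2\leq C .
\end{equation}
In particular, $\{u(t)>0\}=\M$ for all $t\in[0,T]$.
\end{prop}
\begin{proof}
The set $\{1/2<U<2\}$ is covered by the three sets $\{h<U<2h\}$ with $h=\frac12,\frac34,1$. So the energy and the dissipation of $U$ in it are at most $A^2:=C(n)K$. Choose $r$ with $A\sqrt r<1/4$ and $2rK^{n/4}\leq1$. The second condition ensures that $(-r,r)$ lies in one period.

Let $I$ be the component of $\{t\in[0,T]:|U(0,t)-1|\leq1/4\}$ containing $t_0$. For $t\in I$, the Cauchy--Schwarz inequality shows that $U(\cdot,t)$ cannot reach $1/2$ or $2$ in $(-r,r)$. Hence \eqref{patchbd} holds on $(-r,r)\times I$. By Proposition~\ref{P:holder}, $|U(0,t)-1|\leq CA|t-t_0|^{1/8}$ for $t\in I$ with $|t-t_0|\leq r^4$. If $\tau\leq r^4$ and $CA\tau^{1/8}<1/4$, then $I$ contains $[t_0-\tau,t_0+\tau]\cap[0,T]$. Since $\tau$ does not depend on $\lambda$, positivity propagates both forward and backward through $[0,T]$.
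\end{proof}

Thus a uniformly regular solution solves a uniformly parabolic equation in every patch of $(\M,dx^2;\rho)$, on a common time interval.

\begin{theorem}\label{T:uniq}
Let $n>0$. Two weak solutions $u,v$ that have the same initial value and are uniformly regular on $[0,T]$ coincide on $[0,T]$.
\end{theorem}
\begin{proof}
Take $r,\tau$ from Proposition~\ref{P:atlas}, valid for both solutions, and let $T'\leq\min\{T,\tau,(r/2)^4\}$. Both solutions vanish off $\M$, and
$$\omega:=\sup\Big\{\frac{|u(x,t)-v(x,t)|}{u_0(x)}:x\in\M,\ t\leq T'\Big\}\leq\frac32 .$$
Fix $x_0\in\M$. Let $U,V$ be the local representations at $x_0$ and height $u_0(x_0)$, and put $W:=U-V$. On $(-r,r)\times[0,T']$ we have $|W|\leq2\omega$ and
$$W_t+j_y=0,\qquad j=U^nW_{yyy}+F,\qquad F:=(U^n-V^n)V_{yyy}.$$
By \eqref{patchbd}, $\iint F^2\leq C\omega^2$. Let $\zeta\in C_c^\infty((-r,r),[0,1])$ equal $1$ on $(-r/2,r/2)$. For $t>0$,
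$$\frac12\frac{d}{dt}\int\zeta^6W_y^2=-\int j\,(\zeta^6W_y)_{yy},$$
and $W(t)\to0$ in $H^1$ as $t\to0$. Proposition~\ref{P:patch} gives
$$\sup_{t\leq T'}\int\zeta^6W_y^2+\int_0^{T'}\int\zeta^6j^2\leq C\omega^2 .$$
Now Proposition~\ref{P:holder} yields $|W(0,t)|\leq C\omega t^{1/8}$, with $C$ independent of $x_0$. The supremum over all patches gives $\omega\leq C(T')^{1/8}\omega$. Hence $\omega=0$ for some $T'$ depending only on $n$ and the bound $K$. The argument can be repeated from time $T'$ with the same constants, and it reaches $T$ in finitely many steps.
\end{proof}

\subsection{\bf Propagation of uniform regularity}
In this subsection $0<n<8$, and $u$ is an arbitrary weak solution. For fixed $T$ put
$$\se(h):=h^{n/4-2}\Big(\sup_{t\leq T}\int_{\{u<h\}}u_x^2+\int_0^T\int_{\{0<u<h\}}u^nu_{xxx}^2\Big).$$
We know nothing about $u$ near its zeros. We therefore compute the energy {\em above} the height $h$, where $u$ is smooth, and subtract it from (W2).

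Fix $\theta\in C^\infty(\R,[0,1])$ with $\theta=0$ on $(-\infty,1]$ and $\theta=1$ on $[2,\infty)$. Differentiating in time and integrating by parts, we find
\begin{equation}\label{high}
\frac12\int\theta(u/h)u_x^2\,\Big|_0^t+\int_0^t\int\theta(u/h)u^nu_{xxx}^2=-\int_0^t\Pi_h,
\end{equation}
where
$$\Pi_h:=\int J\Big(\frac2h\theta'(u/h)u_xu_{xx}+\frac1{2h^2}\theta''(u/h)u_x^3\Big).$$
The lower limit $0$ is permitted by the strong convergence $u(t)\to u_0$ and the following estimate. If $h\leq\|u\|_\infty$ and $\se(4h)\leq C_0$, then
\begin{equation}\label{flux}
\int_0^T|\Pi_h|\,dt\leq C_1T^{1/8}(1+T)^{7/8}h^{2-n/4},
\end{equation}
where $C_1$ depends only on $n$, $C_0$ and a bound for $\|u\|_\infty$.

To prove \eqref{flux}, pass to \eqref{loc} with $\lambda=h$. Then $\int_{\{U<4\}}U_y^2\leq16C_0$ at each time, and $D(t):=\int_{\{1/2<U<4\}}U_{yyy}^2$ satisfies $\int_0^TD\leq C$. As in Proposition~\ref{P:atlas}, each point with $1\leq U\leq2$ is the center of an interval of fixed length on which $1/2<U<4$. The Gagliardo--Nirenberg inequalities on that interval give
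$$|U_y|\leq C(1+D)^{1/8},\qquad|U_{yy}|\leq C(1+D)^{3/8}\qquad\text{on }\{1\leq U\leq2\}.$$
Consequently
$$\int_{\{1\leq U\leq2\}}|U_{yyy}|\,|U_y|\,\big(|U_{yy}|+U_y^2\big)\leq CD^{1/2}(1+D)^{3/8}\leq C(1+D)^{7/8},$$
and H\"older's inequality in time proves \eqref{flux}.

\begin{prop}\label{P:prop}
Let $0<n<8$ and $\sk(u_0)+\|u_0\|_{H^1}\leq K$. There is $T=T(n,K)>0$ such that every weak solution is uniformly regular on $[0,T]$.
\end{prop}
\begin{proof}
Put $C_0:=6K+1$, and choose $T\leq1$ with $6C_1T^{1/8}\leq1$. For $h>\|u\|_\infty$, (W2) gives $\se(h)\leq\frac32\sk(u_0)\leq C_0$. Suppose that $h\leq\|u\|_\infty$ and $\se(4h)\leq C_0$. Subtracting \eqref{high} from (W2), we get for $t\leq T$
$$\frac12\int_{\{u<h\}}u_x(t)^2+\int_0^t\int_{\{0<u<h\}}u^nu_{xxx}^2\leq\frac12\int_{\{u_0<2h\}}|u_0'|^2+\int_0^T|\Pi_h| .$$
By \eqref{flux}, $\se(h)\leq3(2K+2C_1T^{1/8})\leq C_0$. Descending induction gives $\se(h)\leq C_0$ for every $h>0$, whence $\sK_T(u)\leq4C_0$.
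\end{proof}

\section{\bf Applications}

\subsection{\bf Uniqueness on the circle}

\begin{proof}[Proof of Theorem~\ref{Thm1}{\rm(a)}]
Only heights $h<\|u\|_\infty$ contribute to $\sK_T(u)$. For $n\geq8$, (W2) therefore gives
$$\sK_T(u)\leq2\|u\|_\infty^{n/4-2}\|u_0'\|_2^2$$
for every weak solution and every $T$. Proposition~\ref{P:atlas} and Theorem~\ref{T:uniq} give constancy of the zero set and uniqueness. Existence and continuous dependence then follow from Proposition~\ref{P:BF}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm2}]
Let $T^*$ be the supremum of all $T$ such that every weak solution is uniformly regular on $[0,T]$. By Proposition~\ref{P:prop}, $T^*>0$. By Theorem~\ref{T:uniq} and Proposition~\ref{P:atlas}, all weak solutions agree and keep their zero set on $[0,T^*)$.

Let $T<T^*$. Since $n<8$, a geometric series shows that $\sup_h\se(h)\leq C\sK_T(u)$. Letting $h\to0$ in \eqref{high} and using \eqref{flux}, we obtain equality in (W2) at time $T$. So every weak solution, restarted at time $T$, is again a weak solution. If $\sk(u(T))$ stayed bounded along a sequence $T\uparrow T^*<\infty$, Proposition~\ref{P:prop} would extend uniform regularity beyond $T^*$, a contradiction.

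It remains to check the two sufficient conditions. For a function $g$ on $[0,1]$ and $a>0$, write $g_a:=\max\{-a,\min\{g,a\}\}$. Integration by parts gives
\begin{equation}\label{BV}
\int_{\{|g|<a\}}|g'|^2=\int_0^1g_a'\,g'\leq a\big(2\|g'\|_\infty+\operatorname{Var}g'\big).
\end{equation}
With $g=u_0$ this settles the case $n\geq4$. If $0\le u_0\in C^4$, then on $[0,1]$ it is a finite sum $\sum g_i^2$ with $g_i\in C^{1,1}$, by the lemma of C.~Fefferman and D.~H.~Phong \cite{FP78}; see also \cite{Bony}. On $\{u_0<h\}$ we have $|g_i|<\sqrt h$ and $|u_0'|^2\leq4h\sum|g_i'|^2$. So \eqref{BV} gives $\int_{\{u_0<h\}}|u_0'|^2\leq C\min\{h^{3/2},1\}$, and $\sk(u_0)<\infty$ for $n\geq2$.
\end{proof}

\subsection{\bf Two and three dimensions}
Let $m$, $n$ and $u_0$ be as in Theorem~\ref{Thm3}. An {\em energy-dissipating weak solution} is a nonnegative $u\in L_{\infty,loc}([0,\infty);H^1\cap L_1(\R^m))$ with $u(t)\to u_0$ in $L_1$ that has the following properties on bounded time intervals.
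\begin{itemize}
\item[(G1)] $\nabla u^{(n+2)/6}\in L_6$, so that $u(t)$ is continuous for a.e.\ $t$. Moreover,
$$\cD(u):=u^n|\nabla\Delta u|^2+u^{n-2}|\nabla u|^2|\nabla^2u|^2+u^{n-4}|\nabla u|^6\in L_1 .$$
Such expressions are computed in the open set $\{u(t)>0\}$ and are zero elsewhere.
\item[(G2)] $u_t+\div J_u=0$ in distributions, where $J_u:=u^n\nabla\Delta u$.
\item[(G3)] For $\zeta\in C_c^\infty(\R^m,[0,1])$ and a.e.\ $t$,
$$\frac12\int\zeta^6|\nabla u(t)|^2+\int_0^tR_\zeta(u)\leq\frac12\int\zeta^6|\nabla u_0|^2,\qquad R_\zeta(u):=\int J_u\cdot\nabla\div(\zeta^6\nabla u).$$
\end{itemize}
The solutions of Gr\"un \cite{Gr04} satisfy (G1) and (G2). N.~De~Nitti and J.~Fischer \cite[Appendix]{DF22} showed that every solution in his class satisfies (G3). We use the representative that is weakly continuous in $H^1$, for which (G3) holds at every time.

Put $\sD:=\int\zeta^6\cD(u)$ and $\sZ:=\int_{\operatorname{supp}\zeta}u^{n+2}$. The weighted Bernis inequality \cite{Gr01,Gr04} states that
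$$\sD\leq C\int\zeta^6u^n|\nabla\Delta u|^2+C_\zeta\sZ .$$
For $2\le n<3$ it results from integrating the divergences of $\zeta^6u^{n-3}|\nabla u|^4\nabla u$ and $\zeta^6u^{n-2}|\nabla u|^2(\Delta u\nabla u+4\nabla^2u\nabla u)$. Zeros of $u$ do no harm, since an additional factor $\theta(u/h)$ produces errors bounded by $C\int_{\{h\leq u\leq2h\}}\cD(u)\to0$. Next, H\"older's inequality and one integration by parts, with the same cut-off, give
$$\int\zeta^2u^n|\nabla u|^2\leq\sD^{1/3}\sZ^{2/3},\qquad\int\zeta^4u^n|\nabla^2u|^2\leq C_\zeta\big(\sD^{2/3}\sZ^{1/3}+\sD^{1/2}\sZ^{1/2}\big).$$
Expanding $R_\zeta(u)$, we conclude that for a.e.\ $t$
\begin{equation}\label{coer}
R_\zeta(u)\geq c\,\sD-C_\zeta\sZ .
\end{equation}
From now on $\zeta$ is supported in $B_1$ and equals $1$ on $B_{1/2}$.

We next construct a classical solution. Since $u_0\geq0$ has bounded second derivatives, $|\nabla u_0|^2\leq Cu_0$. Because $n\geq2$, it follows that on $\M$
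$$|\nabla^ku_0|\leq C_ku_0\rho^{-k},\qquad|\nabla^k\rho|\leq C_k\rho^{1-k},\qquad k\geq1 .$$
In particular, $\rho$ is Lipschitz on $\R^m$. Fix $r>0$ so small that $\frac12\le\rho/\rho(x_0)\le2$ on the cube $x_0+r\rho(x_0)(-1,1)^m$ for all $x_0\in\M$. Take a maximal family of these cubes whose concentric tenths are disjoint. It has finite multiplicity, and the concentric halves cover $\M$. With this atlas, $(\M,dx^2;\rho)$ is a singular manifold.

Let $bc^{s,\vartheta}(\M)$ be the weighted little H\"older spaces of \cite{Shao}. For integer order $k$ the norm is $\max_{i\leq k}\|\rho^{\vartheta+i}\nabla^iw\|_\infty$. Put $\vartheta:=-4/n$, $E_0:=bc^{5/2,\vartheta}(\M)$ and $E_1:=bc^{13/2,\vartheta}(\M)$. By \cite[Section~3.1]{Shao}, a fourth order operator has continuous maximal regularity on $(E_1,E_0)$ if its principal symbol is $\sim\rho^4|\xi|^4$ and its coefficients of order $i$ lie in $bc^{5/2,-i}(\M)$.

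As in \cite[Section~4.4]{Shao}, the map $w\mapsto\div(w^n\nabla\Delta w)$ is smooth from the open set $O:=\{w\in E_1:\inf w/u_0>0\}$ to $E_0$. Its derivative at each $w\in O$ is an operator of the kind just described, and $u_0\in O$. The local existence theorem of \cite{Ang90} gives a solution
$$v\in C([0,T_0],O)\cap C^1([0,T_0],E_0)$$
of \eqref{TFE} on $\M$.

The following a priori bound is of waiting-time type; compare \cite{DGG01}. The induction over scales is borrowed from \cite{DF22}.

\begin{prop}\label{P:scales}
There are $T_1,C>0$, depending only on $n$ and $u_0$, with the following property. Let $u$ be an energy-dissipating weak solution, let $x_0\in\R^m$, and let $R>0$ satisfy $R\geq r\rho(x_0)$. Then $u_R(y,t):=R^{-4/n}u(x_0+Ry,t)$ obeys $\|u_R(t)\|_{H^1(B_1)}\leq C$ for $t\leq T_1$.
\end{prop}
\begin{proof}
Since $\rho$ is Lipschitz and $n<4$, the functions $u_R(0)$ and $\nabla u_R(0)$ are uniformly bounded on $B_1$. Let $T_1\leq1$ and $A(R):=\int_0^{T_1}\int_{B_1}u_R^{n+2}$. Because $H^1\hookrightarrow L_{n+2}$, we have $A(R)\leq1$ for large $R$.

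Suppose that $A(R)\leq1$. By (G3) and \eqref{coer},
$$\sup_{t\leq T_1}\int_{B_{1/2}}|\nabla u_R|^2+\int_0^{T_1}\int_{B_{1/2}}\cD(u_R)\leq C .$$
Hence the flux of $u_R$ is bounded in $L_1(B_{1/2}\times(0,T_1))$, and (G2) bounds a weighted mean of $u_R(t)$ over $B_{1/2}$. By Poincar\'e's inequality, $\|u_R(t)\|_{H^1(B_{1/2})}\leq C$. In other words, $\|u_{R/2}(t)\|_{H^1(B_1)}\leq C$. Thus $A(R/2)\leq CT_1\leq1$ if $T_1$ is small, and descending induction applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm3}]
Let $u$ be an energy-dissipating weak solution, and let $T\leq\min\{T_0,T_1\}$. For $x_0\notin\M$ we may let $R\to0$ in Proposition~\ref{P:scales}. This shows that $u(t)=0$ a.e.\ off $\M$. It remains to prove that $u=v$ on $\M$.

(i) For $x_0\in\M$ put $R:=r\rho(x_0)$, $U:=u_R$, $V:=v_R$ and $W:=U-V$. On $B_1\times[0,T]$ we have $V\sim1$, and the derivatives $\nabla^kV$, $k\leq6$, and $\nabla^kV_t$, $k\leq2$, are bounded. Also $\|U(t)\|_{H^1(B_1)}\leq C$. All bounds are uniform in $x_0$. Each patch $x_0+RB_1$ is covered by a bounded number of half patches $x_j+r\rho(x_j)B_{1/2}$ with $\rho(x_j)\sim\rho(x_0)$.

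Use (G3), and test (G2) with $\div(\zeta^6\nabla V)$. This gives $\frac12\int\zeta^6|\nabla W(t)|^2\leq\int_0^t\mathcal R$, where
$$\mathcal R:=-R_\zeta(U)+\int J_U\cdot\nabla\div(\zeta^6\nabla V)-\int\zeta^6\nabla W\cdot\nabla V_t .$$

(ii) Adapting a device from \cite{CFM}, we call a time {\em good} for the patch if $|W|\leq V/2$ on $B_1$, and {\em bad} otherwise. Put
$$\sd:=\int\zeta^6|J_U-J_V|^2\ \text{ at good times},\qquad\sd:=1+\int\zeta^6\cD(U)\ \text{ at bad times}.$$
At almost every good time, $U\in H^3_{loc}(B_1)$ and
$$\mathcal R=-\int(J_U-J_V)\cdot\nabla\div(\zeta^6\nabla W),\qquad J_U-J_V=U^n\nabla\Delta W+O(|W|).$$
Then Proposition~\ref{P:patch} gives $\mathcal R\leq-c\,\sd+C\|W\|^2_{L_2(B_1)}$. At almost every bad time, \eqref{coer} and the $H^1$-bound give $\mathcal R\leq-c\,\sd+C$. In both cases, $\int\zeta^3|J_U-J_V|\leq C\sqrt{\sd}$.

Define the finite numbers
$$P:=\sup_{x_0\in\M}\,\sup_{t\leq T}\|W(t)\|^2_{L_2(B_1)},\qquad N:=\sup_{x_0\in\M}|\{t\leq T:t\text{ is bad}\}| .$$
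The preceding estimates, and (G2) tested with $\zeta^6$, show that in every patch and for $t\le T$
\begin{equation}\label{rel}
\int\zeta^6|\nabla W(t)|^2+\Big(\int\zeta^6W(t)\Big)^2+\int_0^T\sd\leq C(TP+N).
\end{equation}
By covering and Poincar\'e's inequality, $P\leq C(TP+N)$.

(iii) Let $\varepsilon>0$. Suppose that $|W|>V/2$ somewhere in $B_{1/2}$ at time $t$. Then $t$ is bad. If also $\sd(t)\leq1/\varepsilon$, Morrey's inequality gives $U^{(n+2)/6}$ a modulus of continuity on $B_{1/2}$ that depends only on $\varepsilon$. Hence $\|W(t)\|^2_{L_2(B_1)}\geq c_\varepsilon$. So the set of all times at which $|W|>V/2$ somewhere in $B_{1/2}$ has measure at most $\varepsilon\int_0^T\sd+C_\varepsilon TP$.

The condition $|u-v|>v/2$ does not depend on the patch. By covering and \eqref{rel},
$$N\leq C\varepsilon(TP+N)+C_\varepsilon TP .$$
Fixing $\varepsilon$ small, we get $N\leq CTP$, and then $P\leq CTP$. The constant depends only on $n$ and $u_0$. For small $T$ it follows that $P=0$.
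\end{proof}

\section{\bf Sharpness of the exponent}

This section proves Theorem~\ref{Thm1}(b).

\subsection{\bf Small exponents}
For $0<n<4$ we recall the classical entropy argument; see \cite{BBD95}. The function $u_0(x):=x(1-x)$, $x\in[0,1]$, is a stationary weak solution. Let $u^\varepsilon$ be the solution from Proposition~\ref{P:BF}(a) with initial value $u_0+\varepsilon$. Put $G_\varepsilon(s):=\varepsilon/(2s)+G(s)\ge0$, where $G''(s)=s^{1-n}$ and $G(1)=G'(1)=0$. Since $G_\varepsilon''f_\varepsilon=s$,
$$\frac{d}{dt}\int G_\varepsilon(u^\varepsilon)=\int u^\varepsilon u^\varepsilon_xu^\varepsilon_{xxx}=-\int u^\varepsilon(u^\varepsilon_{xx})^2 .$$
For $n<4$, $\int G_\varepsilon(u_0+\varepsilon)$ stays bounded as $\varepsilon\to0$. A limit $u$ of the $u^\varepsilon$ therefore satisfies $\iint_{\sP}uu_{xx}^2<\infty$, which the stationary solution does not.

\subsection{\bf A chain of droplets}
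From now on $4\leq n<8$ and $\gamma=n-7/4$. We place droplets between thin necks at the points $\pm4^{-k}$. The $k$-th neck will be tuned to hold until a time $t_k$ that is small, but long compared with the relaxation time $\tau_k$ of the liquid it encloses. This liquid then has time to cover the origin. Put
$$\ell_k:=4^{-k},\qquad H_k:=\frac{2^{-k}}{k},\qquad\eta_k:=k^{-4},\qquad\tau_k:=\frac{\ell_k^4}{H_k^n}=k^n2^{-(8-n)k},$$
$$t_k:=2^{-(8-n)k/2},\qquad N_k:=\frac{t_k}{\tau_k},\qquad\Theta_k:=N_k^{25/24}.$$
Since $n<8$, we have $t_k\to0$, while $N_k$ grows exponentially. We consider $k\geq k_0$ with $k_0=k_0(n)$ large. All constants $c,C$ below depend only on $n$.

Let $I_k:=[(1-\eta_k)\ell_k,(1+\eta_k)\ell_k]$. Define an even continuous function $a$ on $[-\frac12,\frac12]$ as follows. It vanishes at $0$ and on each $I_k$. Over the gap between $I_{k+1}$ and $I_k$, its graph is an isosceles triangle of height $H_k$. To the right of $I_{k_0}$, it equals $H_{k_0}\min\{1,x/\ell_{k_0}-1-\eta_{k_0}\}$.

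Fix even smooth functions $\psi,\psi_0$ with values in $[0,1]$. Let $\psi=1$ for $\frac34\leq|y|\leq\frac54$, with support in $\frac12<|y|<\frac32$. Let $\psi_0=1$ on $[-2,2]$, with support in $(-3,3)$. For an integer $L>k_0$ and $\mathbf h=(h_k)_{k_0\leq k<L}$ with $h_k\in(0,1]$, set
\begin{equation}\label{data}
u_0^{L,\mathbf h}(x):=a(x)+\sum_{k_0\leq k<L}h_kH_k\psi(x/\ell_k)+H_L\psi_0(x/\ell_L).
\end{equation}
These functions are positive. They are bounded in $H^1$, because $H_k^2/\ell_k=k^{-2}$. By Proposition~\ref{P:BF}, the corresponding solution $u$ is positive and even, and it depends continuously on $\mathbf h$.

The rescaled function $u_k(y,s):=H_k^{-1}u(\ell_ky,\tau_ks)$ solves the same equation, and
\begin{equation}\label{Ek}
\sup_s\int(\partial_yu_k)^2\,dy+\iint u_k^n(\partial_y^3u_k)^2\,dy\,ds\leq Ck^2 .
\end{equation}
Put $M_k(y,s):=\int_0^yu_k(\cdot,s)$. For $k_0\le k<L$ the initial values satisfy
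\begin{equation}\label{init}
\begin{gathered}
u_k(y,0)=h_k\ \text{ if }|y-1|\leq\eta_k,\qquad u_k(y,0)\leq2\ \text{ if }|y-1|\leq2\eta_k,\\
u_k(y,0)\geq c\,(|y-1|-\eta_k)\ \text{ on }[\tfrac13,2],\qquad m_k:=M_k(1,0)\geq\tfrac13 .
\end{gathered}
\end{equation}
We measure the thinness of the $k$-th neck by
$$S_k(s):=\int_{1/2}^{3/2}u_k(y,s)^{-\gamma}\,dy .$$

\begin{prop}\label{P:tune}
For each $L$ there is $\mathbf h$ such that
\begin{equation}\label{tune}
\min_{0\leq s\leq N_k}S_k(s)=\Theta_k,\qquad k_0\leq k<L .
\end{equation}
\end{prop}
\begin{proof}
The left side is a continuous function $F_k(\mathbf h)$. If $h_k=1$, then $F_k\leq S_k(0)\leq C<\Theta_k$. Next apply Proposition~\ref{P:dry} to the interior of $I_k$, with $\delta$ so small that $\eta_k(\delta/H_k)^{-\gamma}>\Theta_k$. We obtain $h_k^-\in(0,1)$ such that $F_k>\Theta_k$ when $h_k=h_k^-$. Both inequalities hold for all values of the other parameters. The Poincar\'e--Miranda theorem on $\prod_k[h_k^-,1]$ gives \eqref{tune}.
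\end{proof}

\subsection{\bf Filling the origin}
Fix $L$, and fix $\mathbf h$ as in Proposition~\ref{P:tune}. Let $k_0\leq k<L$ and $0\leq s\leq N_k$. By \eqref{tune}, $u_k(\cdot,s)\leq1$ somewhere in $[\frac12,\frac32]$. So \eqref{Ek} gives $u_k\leq Ck$ on $[-4,4]$. For any cut-off $\phi$ as in Proposition~\ref{P:ent} with $\|\phi\|_{C^2}\leq Ck^8$, we infer that
\begin{equation}\label{growth}
\int\phi(y,M_k)^4u_k^{-\gamma}\,dy\,\Big|_{s'}^{s}\leq Ck^{144}N_k\leq\frac{\Theta_k}4,\qquad0\leq s'\leq s\leq N_k .
\end{equation}
Put $b_k:=1-3\eta_k$. We first show that the neck confines the liquid.

\begin{prop}\label{P:conf}
For $0\leq s\leq N_k$ we have $u_k(b_k,s)\leq C/k$ and $M_k(b_k,s)\geq1/4$.
\end{prop}
\begin{proof}
Let $Q_j$ be the closed square with center $(1,m_k)$ and half side $j\eta_k$. Choose $\phi$ with $\|\phi\|_{C^2}\leq Ck^8$ that equals $1$ on $([\frac12,\frac32]\times\R)\setminus Q_5$ and vanishes both on $Q_4$ and for $y\notin(\frac13,2)$. By \eqref{init}, $\phi(y,M_k(y,0))=0$ for $|y-1|\leq2\eta_k$. So the integral in \eqref{growth} is at most $C\eta_k^{-\gamma}\leq\Theta_k/4$ at time $0$, and at most $\Theta_k/2$ at time $s$.

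Since $S_k(s)\geq\Theta_k$, there is a point $y_*$ with $(y_*,M_k(y_*,s))\in Q_5$ and $u_k(y_*,s)^{-\gamma}\geq\Theta_k/2$. In particular $u_k(y_*,s)\leq1/k$. By \eqref{Ek},
$$u_k(y,s)\leq1/k+Ck\sqrt{\eta_k}\leq C/k\qquad\text{for }|y-1|\leq5\eta_k .$$
Finally, $M_k(b_k,s)\geq M_k(y_*,s)-C\eta_k\geq\frac13-C\eta_k\geq\frac14$.
\end{proof}

\begin{prop}\label{P:fill}
For each $k_0\leq k<L$ there is $s_k\leq N_k$ such that $u_k(0,s_k)\geq1/4$ and $u_k(\cdot,s_k)\geq1/144$ on $[-\frac34,\frac34]$.
\end{prop}
\begin{proof}
We use descending induction on $k$. In the variables of $u_k$, the time $t_{k+1}$ is $\mu N_k$, where $\mu:=2^{-(8-n)/2}<1$.

(i) The interval $[0,b_k]$ is covered by
$$\big(-\tfrac3{16},\tfrac3{16}\big),\qquad\big(\tfrac18,\tfrac38\big),\qquad\big(\tfrac13,1-2\eta_k\big).$$
For each of these intervals, there is a time $s'\leq\mu N_k$ at which the integral of $u_k^{-\gamma}$ over it is at most $C\Theta_k$. For the third interval, take $s'=0$ and use \eqref{init}. If $k+1=L$, then $s'=0$ also works for the first two, by the last term in \eqref{data}. If $k+1<L$, use the induction hypothesis for the first. For the second, use \eqref{tune} at the level $k+1$ and the inequality $\Theta_{k+1}\leq C\Theta_k$.

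Apply \eqref{growth} to three cut-offs that depend only on $y$, are supported in these intervals, and have maximum $1$ at every point of $[0,b_k]$. We obtain $\int_0^{b_k}u_k^{-\gamma}\leq C\Theta_k$ for all $s\in[\mu N_k,N_k]$. By H\"older's inequality,
$$\int_0^{b_k}u_k^{2-n}\,dy\leq CN_k^{\,q},\qquad q:=\frac{25}{24}\cdot\frac{n-2}{n-7/4}<1 .$$

(ii) By \eqref{Ek} there is $s_k\in[\mu N_k,N_k]$ such that $w:=u_k(\cdot,s_k)$ satisfies $\int w^n(w''')^2\leq Ck^2/N_k$. Consider the even function
$$\sigma:=ww''-\tfrac12(w')^2=2w^{3/2}(\sqrt w)'' .$$
Since $\sigma'=ww'''$, its oscillation on $[-b_k,b_k]$ is at most
$$\Big(\int_0^{b_k}w^{2-n}\Big)^{1/2}\Big(\int w^n(w''')^2\Big)^{1/2}\leq CkN_k^{(q-1)/2}<\frac1{32}.$$

By Proposition~\ref{P:conf}, the maximum of $w$ on $[-b_k,b_k]$ is at least $1/4$, while $w(\pm b_k)<1/8$. Hence $w+y^2/8$ attains its maximum at an interior point. There $w\geq1/8$ and $w''\leq-1/4$, so that $\sigma\leq-1/32$.

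It follows that $\sigma<0$ on $[-b_k,b_k]$, that is, $\sqrt w$ is concave there. Being even, $w$ is maximal at $0$, so $w(0)\geq1/4$. Concavity gives $\sqrt{w(y)}\geq\frac12(1-|y|/b_k)\geq\frac1{12}$ for $|y|\leq\frac34$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm1}{\rm(b)} for $4\leq n<8$]
Let $u^L$ be the solution obtained from Proposition~\ref{P:tune}. Along a subsequence $L\to\infty$, each parameter $h_k$ converges in $[0,1]$. The terms of the sum in \eqref{data} have disjoint supports, and their squared $H^1$-norms are at most $Ck^{-2}$. The last term in \eqref{data} tends to $0$ in $H^1$. Hence the data converge in $H^1$ to some $u_0\geq0$ with $u_0(0)=0$. By Propositions~\ref{P:BF} and \ref{P:fill}, a further subsequence of $u^L$ converges to a weak solution $u$ with
$$\max_{0\leq t\leq t_k}u(0,t)\geq H_k/4\qquad\text{for every }k\geq k_0 .$$

On the other hand, the functions $(u_0-1/j)_+$ vanish near $0$ and converge to $u_0$ in $H^1$. Let $\tilde u^j$ be weak solutions with these data, obtained as limits of positive solutions. By Proposition~\ref{P:dry}, $\tilde u^j(0,t)=0$ for all $t$. A subsequence converges to a weak solution $\tilde u$ with initial value $u_0$ and $\tilde u(0,t)=0$ for all $t$. By a diagonal argument, $\tilde u$ is also a limit of positive solutions whose data converge to $u_0$ in $H^1$. Since $t_k\to0$, the solutions $u$ and $\tilde u$ differ on every interval $(0,T)$.
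\end{proof}

\begin{thebibliography}{99}

\bibitem{Ama13} H.~Amann, Function spaces on singular manifolds. {\em Math. Nachr.} 286 (2013), 436--475.

\bibitem{Ang90} S.~B.~Angenent, Nonlinear analytic semiflows. {\em Proc. Roy. Soc. Edinburgh Sect. A} 115 (1990), 91--107.

\bibitem{BBD95} E.~Beretta, M.~Bertsch, R.~Dal~Passo, Nonnegative solutions of a fourth-order nonlinear degenerate parabolic equation. {\em Arch. Rational Mech. Anal.} 129 (1995), 175--200.

\bibitem{Be96} F.~Bernis, Finite speed of propagation and continuity of the interface for thin viscous flows. {\em Adv. Differential Equations} 1 (1996), 337--368.

\bibitem{BF90} F.~Bernis, A.~Friedman, Higher order nonlinear degenerate parabolic equations. {\em J. Differential Equations} 83 (1990), 179--206.

\bibitem{BP96} A.~L.~Bertozzi, M.~Pugh, The lubrication approximation for thin viscous films: regularity and long-time behavior of weak solutions. {\em Comm. Pure Appl. Math.} 49 (1996), 85--123.

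\bibitem{Bony} J.-M.~Bony, Sommes de carr\'es de fonctions d\'erivables. {\em Bull. Soc. Math. France} 133 (2005), 619--639.

\bibitem{CFM} F.~Cornalba, J.~Fischer, E.~Maringov\'a Kokavcov\'a, H\"older continuity of weak solutions to the thin-film equation in $d=2$. arXiv:2512.24809.

\bibitem{DGG01} R.~Dal~Passo, L.~Giacomelli, G.~Gr\"un, A waiting time phenomenon for thin film equations. {\em Ann. Scuola Norm. Sup. Pisa Cl. Sci.} (4) 30 (2001), 437--463.

\bibitem{DF22} N.~De~Nitti, J.~Fischer, Sharp criteria for the waiting time phenomenon in solutions to the thin-film equation. {\em Comm. Partial Differential Equations} 47 (2022), 1394--1434.

\bibitem{FP78} C.~Fefferman, D.~H.~Phong, On positivity of pseudo-differential operators. {\em Proc. Nat. Acad. Sci. U.S.A.} 75 (1978), 4673--4674.

\bibitem{GKO08} L.~Giacomelli, H.~Kn\"upfer, F.~Otto, Smooth zero-contact-angle solutions to a thin-film equation around the steady state. {\em J. Differential Equations} 245 (2008), 1454--1506.

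\bibitem{GP18} M.~V.~Gnann, M.~Petrache, The Navier-slip thin-film equation for 3D fluid films: existence and uniqueness. {\em J. Differential Equations} 265 (2018), 5832--5958.

\bibitem{GW} M.~V.~Gnann, A.~C.~Wisse, Classical solutions to the thin-film equation with general mobility in the perfect-wetting regime. arXiv:2310.20400.

\bibitem{Gr01} G.~Gr\"un, On Bernis' interpolation inequalities in multiple space dimensions. {\em Z. Anal. Anwendungen} 20 (2001), 987--998.

\bibitem{Gr04} G.~Gr\"un, Droplet spreading under weak slippage: existence for the Cauchy problem. {\em Comm. Partial Differential Equations} 29 (2004), 1697--1744.

\bibitem{John15} D.~John, On uniqueness of weak solutions for the thin-film equation. {\em J. Differential Equations} 259 (2015), 4122--4171.

\bibitem{Shao} Y.~Shao, Continuous maximal regularity on singular manifolds and its applications. {\em Evol. Equ. Control Theory} 5 (2016), 303--335.

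\bibitem{TC26} R.~Taranets, M.~Chugunova, Contact-point behaviour and uniqueness of weak solutions to the thin-film equation. arXiv:2612.00506.

\end{thebibliography}
\end{document}
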